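# Hartshorne's conjecture for quaternionic instantons, and the ADHM construction on ℍPⁿ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every instanton of rank at most $n$ on $\mathbb{HP}^n$ is flat. This is Hartshorne's splitting conjecture for the bundles on $\mathbb{CP}^{2n+1}$ that come from instantons. A non-flat $Sp(m)$-instanton on $\mathbb{HP}^n$ exists if and only if $m\ge n$. In particular, there is no non-flat $SU(2)$-instanton when $n\ge2$. We also extend the ADHM classification to all instantons on $\mathbb{HP}^n$, with no restriction on rank or Chern classes.

## 1. Introduction

An *instanton* on $\mathbb{HP}^n$ is a Hermitian vector bundle $F$ with a unitary connection whose curvature has type $(1,1)$ for every complex structure in the quaternionic structure. No cohomological condition is assumed. The pull-back of $F$ to the twistor space $\mathbb{CP}^{2n+1}$ is a holomorphic bundle $\mathcal F$ [Sa, MS], which splits into line bundles only if $F$ is flat.

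Hartshorne conjectured that rank two bundles on $\mathbb{CP}^N$ split for $N\ge7$ [Ha]. The customary extension of the conjecture concerns ranks less than $N/3$. It predicts that non-flat instantons of small rank do not exist. A second question is whether all instantons on $\mathbb{HP}^n$ are given by linear algebra, as they are on $S^4$.

### Previous results

For $n=1$ all instantons are given by the ADHM construction [ADHM]. For $n\ge2$, instantons were constructed in [Sa, CGK, MS] from linear monads
$$\mathcal O(-1)^k\to\mathcal O^{r+2k}\to\mathcal O(1)^k .$$
Kametani and Nagatomo [KN] proved a completeness theorem for instantons having the Chern classes of such a monad. Related vanishing theorems are in [NN], and [CJMM] is a survey.

A non-trivial bundle given by such a monad has rank at least $2n$ [Fl, Ja]. More generally, for $n\geq 2$ a bundle of rank less than $2n$ on $\mathbb{CP}^{2n+1}$ splits if $H^p_*=0$ for $2\le p\le 2n-1$ [KPR].

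These results do not cover all instantons. Horrocks' rank three bundle on $\mathbb{CP}^5$ comes from an instanton on $\mathbb{HP}^2$ [MS]. Topology does not settle the rank question either: $\mathbb{HP}^2$ carries $SU(2)$-bundles of every charge $k$ with $24\mid k(k+1)$ (see [GS]). I know of no earlier rank bound that grows with $n$ and holds for all instantons.

### New results

**Theorem A.**

1. A non-flat instanton on $\mathbb{HP}^n$ has rank at least $n+1$.
2. A non-flat $Sp(m)$-instanton on $\mathbb{HP}^n$ exists if and only if $m\ge n$.
3. Let $G$ be compact, connected and simple. If $\mathbb{HP}^n$ carries a non-flat $G$-instanton, then $n\le\dim_{\mathbb C}G_{\mathbb C}/P$ for every proper parabolic subgroup $P$. For $G_2,F_4,E_6,E_7,E_8$ this gives $n\le5,15,16,27,57$.

Thus a bundle on $\mathbb{CP}^N$ of rank less than $N/2$ that comes from an instanton is trivial. Part 1 is sharp for $n=1,2$. For $n\ge3$ the least rank lies between $n+1$ and $2n$, and we do not determine it. We make no claim about bundles that do not come from instantons.

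To state the classification, let $V=\mathbb H^{n+1}$, with scalars acting on the right. Regard $V$ as a complex vector space through $i$, and put $v'=vj$. The map $v\mapsto v'$ is antilinear and $v''=-v$.

A *module* is a finite-dimensional graded module $W=\bigoplus W_p$ over the complex exterior algebra $\Lambda V$, with $V$ in degree $1$. Exterior products and the module action are written by juxtaposition. A sesquilinear form on $W$, antilinear in its first argument, is *invariant* if $W_p\perp W_q$ for $p+q\ne0$ and
$$(va,b)=(-1)^p(a,v'b)\qquad(v\in V,\ a\in W_p).\tag{1}$$
A *Hermitian module* is a module with a nondegenerate invariant Hermitian form.

Put $L_x=xx'\in\Lambda^2V$. This element is central and acts self-adjointly, and $L_{xq}=|q|^2L_x$ for $q\in\mathbb H$. Let $L=L_{v_0}+\dots+L_{v_n}$ for a quaternionic basis $v_0,\dots,v_n$, and let $\varepsilon_p=(-1)^{p(p-1)/2}$. We say that $L$ *polarises* $W$ if, for all $p\ge0$:

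- $L^p:W_{-p}\to W_p$ is bijective;
- $\varepsilon_p(a,L^pa)$ is positive definite on $P_{-p}=W_{-p}\cap\ker L^{p+1}$.

An *ADHM module* is a Hermitian module in degrees $-n,\dots,n$ that is polarised by $L$, and for which the complex $(W,x)$ is exact outside degree $0$ for every $x\ne0$.

**Theorem B.** For an ADHM module, the spaces
$$F_x=\{e\in P_0: xe=x'e=0\},$$
with the connection projected from the trivial bundle $P_0$, form an instanton on $\mathbb{HP}^n$. Every instanton arises from an ADHM module, unique up to isometric isomorphism. The numbers $\dim W_p$ are determined by the rank and Chern classes.

For $n=1$ this is the classical theorem, which we use in the proof.

### Method

The starting point is the idea of Devchand, Pontecorvo and Spiro [DPS]: replace an instanton by its $\mathbb H^*$-invariant lift to Swann's hyperkähler cone, and encode the lift by holomorphic data. They use it to describe instantons locally. We use it globally.

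The cone of $\mathbb{HP}^n$ is $V\setminus0$, up to sign. It carries constant vector fields, which do not descend to $\mathbb{HP}^n$. We show that the square of the curvature contracted with such a field is minus the Laplacian of a potential, plus a nonnegative term. The maximum principle then forces the curvature to have large rank.

This identity is modelled on the formula for the density of Dirac zero modes in four dimensions [CG]. The induction in §5 follows a pattern familiar from [Mc, AHK].

## 2. Instantons and modules

The projection $V\setminus0\to\mathbb{HP}^n$ identifies $V/x\mathbb H$ with a tangent space, compatibly with the quaternionic structures. Let $R$ be the curvature of the lift of a unitary connection. Since $R$ is $\mathbb H^*$-invariant, the connection is an instanton exactly when $R$ has type $(1,1)$ for $i$.

We use the following standard facts. Free modules are injective. Every module is the sum of a free module and a *reduced* one, meaning one killed by the top exterior power, and the two summands are unique up to isomorphism. The *stable category* is obtained by setting to zero all maps that factor through free modules. A stable isomorphism between reduced modules is an isomorphism.

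**BGG theorem** [BGG]. Sending $W$ to the complex $(W_p\otimes\mathcal O(p))_p$, whose differential at $[x]$ is multiplication by $x$, gives an equivalence from the stable category to $D^b(\mathbb P_{\mathbb C}(V))$.

This functor commutes with restriction to subspaces of $V$.

For $a,b\in W_{-1}$ and $f\in W_0$, equation (1) gives
$$\begin{gathered}(xa,xb)=(x'a,x'b)=(a,L_xb),\qquad (xa,x'b)=0,\\ (uf,a)=(f,u'a),\qquad (u'f,a)=-(f,ua).\end{gathered}\tag{2}$$

For $x\neq0$ put $Z_x=\{e\in W_0:xe=x'e=0\}$. Call a Hermitian module *admissible* if, for every $x\ne0$:

- over $\Lambda(x\mathbb H)$, it is the sum of a free module and a trivial module in degree $0$;
- the induced form on $F(W)_x=Z_x/L_xW_{-2}$ is positive definite.

The first condition has the following consequences. In nonzero degrees, an element killed by $x$ and $x'$ lies in $L_xW$, and an element killed by $L_x$ lies in $xW+x'W$. In degree zero, inclusion gives isomorphisms
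$$F(W)_x\cong\frac{\ker x}{\operatorname{im}x}\cong\frac{\ker L_x}{xW+x'W},\tag{3}$$
and likewise with $x'$ in the middle term. Write $[y]$ for the class of $y\in W_0\cap\ker L_x$. For $f\in Z_x$ we have $([f],[y])=(f,y)$.

The multiplicities of the summands are determined by the numbers $\dim W_p$. Hence $Z$ and $F(W)$ are smooth bundles on $\mathbb{HP}^n$.

If $e$ is a local section of $Z$, differentiating $xe=x'e=0$ shows that $L_x\,de=0$. If $e=L_xw$, then $[de]=0$. So
$$\nabla[e]=[de]$$
defines a unitary connection. On the cone, its $(0,1)$-part is the holomorphic structure of $\ker x/\operatorname{im}x$. It is therefore a Chern connection, and $F(W)$ is an instanton.

**Proposition 1.** Every instanton is isomorphic to $F(W)$ for a reduced admissible $W$.

*Proof.* Choose a reduced module $W$ corresponding to $\mathcal F$ under BGG.

An invariant form is the same as a module map $W\to W^\dagger$, where $W^\dagger$ is the graded antidual with the action dictated by (1). The module $W^\dagger$ corresponds to $\overline{\sigma^*\mathcal F}^{\,\vee}$, where $\sigma[x]=[x']$. So invariant forms, modulo those factoring through free modules, correspond to holomorphic maps $\mathcal F\to\overline{\sigma^*\mathcal F}^{\,\vee}$. The map attached to a form is the pairing it induces between $\ker x'/\operatorname{im}x'$ and $\ker x/\operatorname{im}x$.

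The fibres of $\mathcal F$ at $[x']$ and $[x]$ are both $F_x$. The metric of $F$ pairs them, and this gives a holomorphic isomorphism because the connection is unitary. Represent it by an invariant form. The conjugate transpose of this form is invariant and induces the same pairing. Their average is therefore Hermitian and a stable isomorphism. It is nondegenerate because $W$ is reduced.

The bundle $\mathcal F$ is trivial on the twistor line $\mathbb P_{\mathbb C}(x\mathbb H)$. BGG on this line gives the first admissibility condition. An element of $Z_x$ defines a holomorphic section on the line, that is, a vector of $F_x$. This identifies $F(W)$ isometrically with $F$. Both connections lift to the Chern connection of $\mathcal F$, so they agree. ∎

In this language the **ADHM theorem** ([ADHM], [DK, §3.3]) says that an instanton of rank $r$ and charge $k$ on $\mathbb{HP}^1$ is $F(A)$ for an admissible module $A=A_{-1}\oplus A_0\oplus A_1$. The dimensions are $k,\ r+2k,\ k$, and the form on $A_0$ is positive definite. We write $|\cdot|$ for the norm on $A_0$.

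**Proposition 2.** Let $W$ be admissible and let $U\subset V$ be a quaternionic subspace of dimension two.

(a) Over $\Lambda U$ there is an orthogonal decomposition $W=A\oplus B$, with $A$ as above and $B$ free.

(b) Write $a=a^A+a^B$ accordingly. If $0\ne y\in U$, $a\in W_{-1}$, and $U$ kills $L_ya$, then $(a,L_ya)=|ya^A|^2$.

*Proof.* (a) Apply the ADHM theorem to the restriction of $F(W)$ to the quaternionic projective line of $U$. BGG gives a stable isomorphism $\iota:A\to W$ over $\Lambda U$. The form of $A$ and the pull-back of the form of $W$ differ by a map $A\to A^\dagger$ that factors through a free module.

Such a map is zero. Indeed, a free module with one generator, in degree $d\le-2$, has no nonzero map to $A^\dagger$. If $d\ge-1$, its socle has degree at least $3$, so it receives no nonzero map from $A$.

Thus $\iota$ is an isometric embedding. Its orthogonal complement is a submodule that is stably zero, hence free.

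(b) Choose $z$ with $U=y\mathbb H\oplus z\mathbb H$. The element $L_ya^B$ lies in the socle of $B$, so it equals $L_yL_zw$ for some $w$. Hence $(a^B,L_ya^B)=(L_zL_ya^B,w)=0$. Now apply (2) to $a^A$. ∎

For $0\neq x\in U$, the space $Z_x\cap A_0$ maps isometrically onto $F(W)_x$.

## 3. An identity on the cone

Let $W$ be admissible and $F=F(W)$. For $u\in V$, let $\partial_u$ and $\bar\partial_u$ denote $\partial/\partial s$ and $\partial/\partial\bar s$ along $x+su$, $s\in\mathbb C$. Thus
$$\partial_ux=u,\qquad\partial_ux'=0,\qquad\bar\partial_{u'}x=0,\qquad\bar\partial_{u'}x'=-u.$$
Put $\Box=\partial_u\bar\partial_u+\partial_{u'}\bar\partial_{u'}$. This is one quarter of the Laplacian in $t\in\mathbb H$ along $x+ut$. Sums $\sum_D$ run over $D\in\{\partial_u,\bar\partial_u,\partial_{u'},\bar\partial_{u'}\}$.

If $e\in Z_x$, then $ue$ is killed by $x$ and $x'$. So we can write
$$ue=L_x\,\alpha(u,e),$$
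where $\alpha(u,e)\in W_{-1}$ is determined modulo $xW+x'W$. Define
$$\psi(u,v)=R(\partial_u,\bar\partial_{v'})\in\operatorname{End}F_x.$$
This is complex bilinear in $u$ and $v$.

**Lemma 3.** Let $e$ be a local section of $Z$ whose class is parallel along the straight rays from $x$. For suitable choices of $\alpha=\alpha(u,e)$ and $\beta=\alpha(u',e)$, we have at $x$
$$\partial_ue=-x'\alpha,\quad\bar\partial_{u'}e=-x\alpha,\quad\partial_{u'}e=-x'\beta,\quad\bar\partial_ue=x\beta,\tag{4}$$
$$\Box e\equiv u\beta-u'\alpha\pmod{L_xW},\tag{5}$$
$$\psi(u,v)[e]=[u\,\alpha(v,e)+v\,\alpha(u,e)].\tag{6}$$
In particular, $\psi$ is symmetric.

*Proof.* Differentiating $xe=x'e=0$ gives
$$x\,\partial_ue=-ue,\quad x'\partial_ue=0,\quad x\,\bar\partial_{u'}e=0,\quad x'\bar\partial_{u'}e=ue.$$
Both derivatives have class zero. By (3), $\partial_ue=-x'a_1$ and $\bar\partial_{u'}e=-xa_2$ for some $a_1,a_2$, and then $L_xa_1=L_xa_2=ue$. Write $a_1-a_2=xw_1+x'w_2$ and take $\alpha=a_1-x'w_2=a_2+xw_1$. This proves half of (4). Replacing $u$ by $u'$ gives the other half.

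Apply $\Box$ to $xe=x'e=0$ and use (4):
$$x\,\Box e=-u\bar\partial_ue-u'\bar\partial_{u'}e=x(u\beta-u'\alpha),$$
$$x'\Box e=-u'\partial_ue+u\,\partial_{u'}e=x'(u\beta-u'\alpha).$$
So the two sides of (5) differ by an element of $Z_x$. Let $f$ be another section of the same kind. The covariant Laplacian of $[e]$ vanishes at $x$, so (2) and (4) give
$$(f,\Box e)=-\tfrac12\sum_D(Df,De)=-(uf,\alpha)-(u'f,\beta)=(f,u\beta-u'\alpha).$$
The difference therefore has class zero, which is (5).

Finally,
$$\begin{aligned}([f],\psi(u,v)[e])&=(\bar\partial_uf,\bar\partial_{v'}e)-(\partial_{v'}f,\partial_ue)\\&=-(u'f,\alpha(v,e))-(v'f,\alpha(u,e)),\end{aligned}$$
and (6) follows from (2). ∎

### The potential

Fix $0\ne v\in V$. Let $\mathcal B$ be the compact manifold of pairs $(U,x\mathbb H)$, where $U$ is a two-dimensional quaternionic subspace containing $v$ and $x\ne0$. When $x\notin v\mathbb H$, the subspace $U$ is determined by $x$. Put
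$$Y_{U,x}=\{e\in Z_x:(\Lambda^2U)e=0\}.$$
In the decomposition of Proposition 2, this is the sum of $Z_x\cap A_0$ and a subspace of $B$ whose dimension depends only on the graded dimension of $B$. The charge is the same on all lines, so this graded dimension is constant. Hence $Y$ is a smooth bundle on $\mathcal B$, and it maps onto the pull-back of $F$.

For $e_1,e_2\in Y_{U,x}$ set $S=ve_1+v'e_2$. This element is killed by $U$, so $S=L_xm$ for some $m\in W_{-1}$. Since $L_x$ has constant rank, $m$ can be chosen smoothly in local families. Define
$$\varphi=(m,L_xm)=|xm^A|^2,$$
where the second equality is Proposition 2(b).

The map $L_x:A_{-1}\to A_1$ is bijective, and $L_xm^A=ve_1^A+v'e_2^A$. It follows that:

- $\varphi$ depends on $e_1,e_2$ only through their classes;
- $|x|^2\varphi$ is a smooth nonnegative function on the pull-back of $F\oplus F$ to $\mathcal B$;
- $\varphi=0$ exactly when $ve_1^A+v'e_2^A=0$, and in particular whenever $x\in v\mathbb H$.

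Define a complex linear map $T:V\to F_x$ by
$$T(u)=\psi(u,v)[e_1]+\psi(u,v')[e_2].$$

**Proposition 4.** Let $x\notin v\mathbb H$. Let $e_1,e_2$ be local sections of $Y$ whose classes are parallel along the rays from $x$, and let $\alpha_i,\beta_i$ be given by Lemma 3. Then at $x$
$$|T(u)|^2+|T(u')|^2=-\Box\varphi+\sum_{i=1}^2\big(|v\alpha_i^A|^2+|v\beta_i^A|^2\big).\tag{7}$$

*Proof.* Put
$$\xi=v\alpha_1+v'\alpha_2,\quad\eta=v\beta_1+v'\beta_2,\quad y=um+\xi,\quad\tilde y=u'm+\eta.$$
By (6), $[y]=T(u)$ and $[\tilde y]=T(u')$. Write $h(a)=(a,L_xa)$ for $a\in W_{-1}$.

Let $m_0$ be the value of $m$ at the base point. Nearby we have
$$\varphi=2\operatorname{Re}(m_0,S)-(m_0,L_xm_0)+(m-m_0,L_x(m-m_0)).$$
Now $\Box L_x=2L_u$. By (5),
$$\Box S=u'\xi-u\eta+L_x(vw_1+v'w_2)$$
for some $w_1,w_2$. The last term pairs with $m$ to give $(S,vw_1+v'w_2)$, which vanishes because $vS=v'S=0$. Hence
$$\Box\varphi=2\operatorname{Re}(m,u'\xi-u\eta)-2(m,L_um)+\sum_Dh(Dm).\tag{8}$$

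Differentiating $L_xm=S$ and using (4) gives
$$L_x\partial_um=x'y,\qquad L_x\bar\partial_{u'}m=xy.$$
So $y_0=y+x\,\partial_um-x'\bar\partial_{u'}m$ lies in $Z_x$, and its class is $T(u)$. By (2), the vectors $y_0$, $x\,\partial_um$ and $x'\bar\partial_{u'}m$ are mutually orthogonal, and
$$(y,y)=|T(u)|^2+h(\partial_um)+h(\bar\partial_{u'}m).$$
Adding the same equation for $u'$ gives
$$\sum_Dh(Dm)=(y,y)+(\tilde y,\tilde y)-|T(u)|^2-|T(u')|^2.$$

On the other hand, expanding with (1) gives
$$(y,y)=(m,L_um)-2\operatorname{Re}(m,u'\xi)+(\xi,\xi),$$
$$(\tilde y,\tilde y)=(m,L_um)+2\operatorname{Re}(m,u\eta)+(\eta,\eta).$$
Substituting in (8), we obtain
$$\Box\varphi=(\xi,\xi)+(\eta,\eta)-|T(u)|^2-|T(u')|^2.$$

By (2), $(\xi,\xi)=\sum_i(\alpha_i,L_v\alpha_i)$. Since $L_ve_i$ vanishes identically, (4) shows that $x$ and $x'$ kill $L_v\alpha_i$. So do $v$ and $v'$. Proposition 2(b) gives $(\alpha_i,L_v\alpha_i)=|v\alpha_i^A|^2$. The same argument applies to $\eta$ and the $\beta_i$. ∎

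## 4. Proof of Theorem A

**Lemma 5.** Let $\mathcal C\subset F\oplus F$ be compact and invariant under parallel transport. Suppose $\varphi$ is not identically zero on its pull-back to $\mathcal B$. Then there are $x$ and $([e_1],[e_2])\in\mathcal C_x$ such that, for all nonzero $u\in(x\mathbb H)^\perp$,
$$|T(u)|^2+|T(u')|^2>0.\tag{9}$$
If $\mathcal C$ consists of pairs $([e],0)$ with $[e]$ a unit vector, then moreover
$$|T(u)|^2+|T(u')|^2>\big|([e],T(u))\big|^2.\tag{10}$$

*Proof.* Take a point where $|x|^2\varphi$ attains its maximum $\lambda>0$, and normalise $|x|=1$. Then $x\notin v\mathbb H$.

Extend the two classes by parallel transport along rays. Lift them to sections $e_i$ of $Y$ with $e_i=e_i^A$ at $x$. For $u\perp x\mathbb H$ we have
$$\varphi(x+ut)\le\frac{\lambda}{1+|u|^2|t|^2},$$
with equality at $t=0$. Hence $\Box\varphi\le-2\lambda|u|^2$, and (7) gives
$$|T(u)|^2+|T(u')|^2\ge2\lambda|u|^2+\sum_i\big(|v\alpha_i^A|^2+|v\beta_i^A|^2\big).\tag{11}$$
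This proves (9).

Now take $e_1=e$ and $e_2=0$, and drop the index. Then
$$(e,um)=-(u'e,m)=-(L_x\beta,m)=-(\beta,ve)=-(v'\beta,e).$$
Since $e\in A_0$, it follows that
$$([e],T(u))=(e,v\alpha^A)-(v'\beta^A,e).$$
By (2), the vectors $v\alpha^A$ and $v'\beta^A$ are orthogonal in the positive definite space $A_0$, and $|v'\beta^A|=|v\beta^A|$. The Bessel and Cauchy–Schwarz inequalities give
$$|([e],T(u))|^2\le|v\alpha^A|^2+|v\beta^A|^2.$$
Together with (11), this proves (10). ∎

Let $F$ be a non-flat instanton, and write $F=F(W)$ by Proposition 1. A $(1,1)$-form is determined by its values on complex lines. So $F$ is non-flat on the projective line of some two-dimensional $U$. Fix such a $U$, its decomposition $W=A\oplus B$, and $0\ne v\in U$. Then:

$(*)$ For some nonzero $x\in U$, the operators $v$ and $v'$ do not both vanish on $Z_x\cap A_0$.

Otherwise $Z_x\cap A_0$ would equal the fixed space $Z_v\cap A_0$ for all $x$, and the connection on the line would be flat.

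**Part 2.** An $Sp(m)$-instanton has rank $2m$ and a parallel antilinear isometry $J$ with $J^2=-1$. Take $\mathcal C=\{(e,Je):|e|=1\}$.

Suppose $\varphi$ vanishes on $\mathcal C$, and identify $F_x$ with $Z_x\cap A_0$ for $x\in U$. Then $ve+v'Je=0$ for all $e$. Replacing $e$ by $ie$ gives $ve=v'Je=0$, contrary to $(*)$. So Lemma 5 applies.

Since $J$ is parallel and antilinear, and $\psi$ is symmetric,
$$J\psi(u,v)=R(\bar\partial_u,\partial_{v'})J=\psi(u',v')J.$$
Therefore
$$JT(u)=\psi(u',v')Je+\psi(u',v)e=T(u').$$
By (9), $T$ is injective on $(x\mathbb H)^\perp$, which has complex dimension $2n$. Hence $m\ge n$.

Conversely, the bundle with fibres $(x\mathbb H)^\perp\subset V$ and the projected connection is the standard non-flat $Sp(n)$-instanton. Adding a trivial bundle gives every $m\ge n$.

**Parts 1 and 3.** Suppose the connection reduces to a compact group $G\subset U(r)$. Let $e_0\in\mathbb C^r$ be a unit vector whose $G$-orbit spans $\mathbb C^r$. We claim that
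$$d:=\dim_{\mathbb C}(\mathbb Ce_0+\mathfrak g_{\mathbb C}e_0)\ge n+1.\tag{12}$$

Let $\mathcal C$ be the associated bundle with fibre $Ge_0\times\{0\}$. By $(*)$, after replacing $v$ by $v'$ if necessary, $\varphi$ is not identically zero on $\mathcal C$. Take $x$ and $e\in F_x$ from Lemma 5.

The curvature takes values in $\mathfrak g_{\mathbb C}$, so the image of $T$ lies in a $d$-dimensional space containing $e$. The conditions
$$T(u)\in\mathbb Ce,\qquad T(u')=0$$
therefore define a complex subspace of $(x\mathbb H)^\perp$ of codimension at most $(d-1)+d$. If $d\le n$, this subspace contains a nonzero $u$. For that $u$ the two sides of (10) are equal, a contradiction. This proves (12).

Part 1 is the case $G=U(r)$.

For part 3, choose an irreducible representation of $G$ whose highest weight line $\mathbb Ce_0$ has stabiliser $P$. The associated instanton is non-flat because $\mathfrak g$ is simple. Here $d=\dim G_{\mathbb C}/P+1$, so (12) gives the result. ∎

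## 5. Proof of Theorem B

### 5.1 Reduced admissible modules are ADHM modules

Exactness outside degree $0$ follows from admissibility. We prove by induction on $n$ that a reduced admissible $W$ lies in degrees $-n,\dots,n$ and is polarised by $\sum L_{v_i}$ for *every* basis. For $n=0$, $W$ is a positive definite space in degree $0$. Let $n\ge1$.

**Descent.** For $v\ne0$, let $W^v=W/\ker L_v$. This is a reduced module over $\Lambda(V/v\mathbb H)$. Give the class $\bar a$ of $a\in W_p$ the degree $p+1$, and put
$$(\bar a,\bar b)=(-1)^{p+1}(a,L_vb).$$
This form is Hermitian, nondegenerate and invariant.

For a two-dimensional $U\ni v$, Proposition 2 gives $W^v=A_{-1}\oplus B/\ker L_v$. The first summand is trivial, of degree $0$ and positive definite. The second is free over $\Lambda(U/v\mathbb H)$. So $W^v$ is admissible, and the induction hypothesis applies to it.

For $a\in W_{-p}$ with $p\ge1$, and $M\in\Lambda^2V$, we have
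$$\varepsilon_{p-1}(\bar a,M^{p-1}\bar a)=\varepsilon_p(a,L_vM^{p-1}a).\tag{13}$$

**Degrees.** If the lowest degree $-p$ of $W$ is negative, admissibility makes $L_v$ injective on $W_{-p}$. Then $W^v_{-p+1}\ne0$, so $p\le n$. By duality, $W$ lies in degrees $-n,\dots,n$.

**Polarisation by a partial sum.** Put $L_i=L_{v_i}$ and
$$V_1=v_1\mathbb H+\dots+v_n\mathbb H,\qquad M_0=L_1+\dots+L_n,\qquad\tau=L_1\cdots L_n.$$

Over $\Lambda V_1$, write $W=C\oplus E$ with $C$ free and $\tau E=0$. The form is nondegenerate on $C$. Otherwise its radical would contain a nonzero socle element $\tau c$, which is orthogonal to $E$ as well. So we may take $E=C^\perp$.

The module $E$ is reduced and admissible over $\Lambda V_1$. By induction, $M_0$ polarises $E$, and $E_{-n}=0$. The degree bound forces $C=\Lambda V_1\otimes W_{-n}$.

Apply (13) to $W^{v_1}$, with $p=n$ and $M=tL_0+L_2+\dots+L_n$, and let $t\downarrow0$. This shows that $\varepsilon_n(a,\tau a)\ge0$ on $W_{-n}$. This form is nondegenerate, so it is positive definite.

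The symplectic element $M_0$ has the Lefschetz property on $\Lambda V_1$, and its primitive spaces are irreducible under $Sp(n)$. By (1), the form on $C$ is $Sp(n)$-invariant. By Schur's lemma it is enough to test positivity on the primitive vectors $w=v_1\cdots v_{n-p}\,a$ with $0\ne a\in W_{-n}$. Repeated use of (1) gives
$$\varepsilon_p(w,M_0^pw)=p!\,\varepsilon_n(a,\tau a)>0.$$
So $M_0$ polarises $W$.

**Polarisation by the full sum.** Let $M_t=M_0+tL_0$ with $t>0$. Suppose that $a\in W_{-p}$, $p\ge1$, and $M_t^pa=0$.

By induction $M_t$ polarises each $W^{v_i}$, and the class of $a$ there is primitive. By (13),
$$\varepsilon_p(a,L_iM_t^{p-1}a)\ge0,$$
with equality only if $L_ia=0$. The sum of these numbers, with weights $t,1,\dots,1$, is $\varepsilon_p(a,M_t^pa)=0$. Hence every $L_ia$ vanishes. So $M_0a=0$, and therefore $a=0$.

Thus $M_t^p:W_{-p}\to W_p$ is bijective for all $t\ge0$. The forms on the primitive spaces are then nondegenerate and vary continuously with $t$. They are positive at $t=0$, hence at $t=1$. This completes the induction.

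### 5.2 ADHM modules are admissible

For $a\in P_{-p}$ and $0\le j\le p$, define
$$K L^ja=j(p-j+1)L^{j-1}a,\qquad *L^ja=\varepsilon_p\frac{j!}{(p-j)!}L^{p-j}a.$$
Then $[L,K]$ is the degree operator, $*^2=1$, and $\langle a,b\rangle=(a,*b)$ is positive definite.

Each $v\in V$ commutes with $L$. So $va=a_0+La_1$ with $a_0\in P_{-p+1}$ and $a_1\in P_{-p-1}$, where $P_1=0$. Substitution gives
$$[K,v]L^ja=-jL^{j-1}a_0+(p-j+1)L^ja_1=(-1)^p\,{*v*}\,L^ja.$$
Together with (1), this shows that the adjoint of $v$ for $\langle\,,\rangle$ is $v^*=[v',K]$.

Fix $x\ne0$, and let braces denote anticommutators. The Jacobi identity now gives
$$\{x,(x')^*\}=0,\qquad\Delta:=\{x,x^*\}=\{x',(x')^*\},\qquad[L,x^*]=-x'.$$
So $\Delta$ commutes with $x$, $x'$, their adjoints, and $L$.

On an eigenspace of $\Delta$ with nonzero eigenvalue, $x$, $x'$ and their adjoints satisfy the canonical anticommutation relations up to scale. Such an eigenspace is therefore free over $\Lambda(x\mathbb H)$.

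The kernel of $\Delta$ is killed by $x$ and $x'$. It is isomorphic to the cohomology of $(W,x)$, so it lies in degree $0$. Since $L$ preserves it, it lies in $P_0$, where the form is positive. Thus $W$ is admissible.

If $e\in P_0$ and $xe=x'e=0$, then $x^*e=[x',K]e=0$. Hence $\ker\Delta=P_0\cap Z_x$. So $F(W)$ is the bundle in Theorem B. Its connection is the projected one, because $([f],\nabla[e])=(f,de)$. By Proposition 1 and §5.1, every instanton arises in this way.

### 5.3 Uniqueness and dimensions

An ADHM module is reduced for degree reasons. By BGG, two ADHM modules with isomorphic instantons are isomorphic as modules. Identify them, and write the second form as $(\cdot,g\,\cdot)$.

Then $g$ is a self-adjoint module automorphism. It preserves each $P_{-p}$, where it relates two positive definite forms. So $g$ is diagonalisable with positive eigenvalues. Its positive square root is a real polynomial in $g$, and it is the required isometry.

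Finally,
$$\operatorname{ch}\mathcal F=\sum_{p=-n}^n(-1)^p\dim W_p\,\operatorname{ch}\mathcal O(p).$$
The classes $\operatorname{ch}\mathcal O(p)$, $|p|\le n$, are linearly independent on $\mathbb{CP}^{2n+1}$. So the rank and Chern classes determine every $\dim W_p$. ∎

In particular, if $\mathcal F$ has the Chern classes of a linear monad, then $W_p=0$ for $|p|\ge2$, and Theorem B reduces to the known monad description.
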